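\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,url}

\newcommand{\cP}{\mathcal{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\BT}{\mathsf{BT}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Selectors, ultrafilters and the Banach--Tarski paradox (in $\ZF$)\footnote{2020 AMS subject classification 03E25; 03E35, 22D55, 28C10. Keywords: Axiom of Choice, Vitali sets, ultrafilters, discontinuous homomorphisms, paradoxical decompositions.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
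\maketitle

\begin{abstract}
We prove in $\ZF$ that the Banach--Tarski paradox follows from the existence of a Vitali set, and also from the existence of a nonprincipal ultrafilter on the integers. By a theorem of Larson and Zapletal, it then follows from the existence of one discontinuous additive function on the reals. We also show that the paradox is consistent with every set of reals having the Baire property and, relative to an inaccessible cardinal, that it does not follow from an injection of $\bbR/\bbQ$ into $\bbR$ together with a discontinuous endomorphism of the circle.
\end{abstract}

The Axiom of Choice ($\AC$) has two classical applications to the problem of measure. Vitali picked one point from each coset of $\bbQ$ in $\bbR$, and so ruled out a countably additive invariant extension of Lebesgue measure to all subsets of the line. Hausdorff, and then Banach and Tarski \cite{BT}, picked one point from each orbit of a nonamenable group of rotations, and so ruled out even a finitely additive extension in dimension three. The second construction appears to need more choice than the first, since $\bbQ$ is amenable and there is no Banach--Tarski paradox in the line or the plane. We show, in Zermelo--Fraenkel set theory ($\ZF$), that it does not: any Vitali set can be used to duplicate the ball. So can any nonprincipal ultrafilter on $\omega$.

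By a \emph{selector} for $\bbR/\bbQ$, or a \emph{Vitali set}, we mean a set of reals with exactly one element in each coset of $\bbQ$. A \emph{motion} of $\bbR^{d}$ is an orientation-preserving isometry. Two sets are \emph{equidecomposable} if the first has a finite partition whose pieces can be carried by motions to a partition of the second. We write $\BT$ for the strong form of the paradox: for every $d \geq 3$, any two bounded subsets of $\bbR^{d}$ with nonempty interior are equidecomposable. The two implications above are Theorems \ref{vitali} and \ref{ultra}.

These results belong to the study of implications between fragments of $\AC$ concerning the reals, for which see \cite{GST}. Larson and Zapletal \cite{LZ} proved in $\ZF$ that a Vitali set exists whenever some homomorphism between separable Banach spaces is discontinuous. Theorem \ref{vitali} strengthens their conclusion to $\BT$. Their hypothesis is strictly weaker than the existence of a Hamel basis, by recent work of Larson and Shelah \cite{LS}. Di Prisco and Todorcevic \cite{DiPT} showed that there is no Vitali set in $L(\bbR)[U]$, the extension of Solovay's model \cite{Solovay} by a generic ultrafilter. Theorem \ref{ultra} is therefore not a special case of Theorem \ref{vitali}, and it shows that $\BT$ holds in that model.

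The closest earlier result that we know of is due to Pawlikowski \cite{Paw}, who built on work of Foreman and Wehrung \cite{FW} to derive the paradox from the Hahn--Banach theorem. His proof applies that theorem to an algebra assembled from all the orbits of a free group. (It follows that the paradox holds in Zapletal's recent model of the Boolean Prime Ideal Theorem with no Vitali set \cite{Z}.) Dougherty and Foreman \cite{DF} showed that the pieces in the paradox can have the Baire property. As remarked in \cite{Enayat}, this is an obstacle to refuting $\BT$ in Shelah's model \cite{Shelah}, where all sets of reals have that property. It does not decide the matter, since the construction uses $\AC$ on a meager set. Corollary \ref{baire} shows that $\BT$ is true in Shelah's model. Finally, Theorem \ref{sharp} shows that natural weakenings of our hypotheses no longer imply $\BT$.

It will be convenient to count points with multiplicity. A \emph{pile} is a bounded function $u \colon \bbR^{d} \to \omega$ with bounded support. For any function $u$ on a space on which $g$ acts, $gu$ is the function $x \mapsto u(g^{-1}x)$. Given piles $u$ and $v$, we write $u \preceq v$ if there are a finite set $F$ of motions and piles $u_{g}$ ($g \in F$) such that
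\[ \sum_{g \in F} u_{g} = u \quad\text{and}\quad \sum_{g \in F} gu_{g} \leq v. \]
Equivalently, there is an injection from $\{(x,j) : j < u(x)\}$ to $\{(x,j) : j < v(x)\}$ which moves the first coordinate of each pair by one of finitely many motions. No choice is needed to pass between the two descriptions, and the passage preserves Borel measurability. Thus $\preceq$ is transitive and compatible with addition. We write $1_{X}$ for the characteristic function of $X$, and $B_{r}$ for the closed ball of radius $r$ about the origin of $\bbR^{3}$.

The usual proofs of $\BT$ use a selector or a cancellation law. The first lemma uses dilations instead.

\begin{lemma}[$\ZF$]\label{scale}
Suppose that $Q \subseteq \bbR^{3}$ is bounded with nonempty interior, and that $(n+1)1_{Q} \preceq n1_{Q}$ for some $n \in \omega$. Then $\BT$ holds.
\end{lemma}

\begin{proof}
Fix $d \geq 3$. Replacing $Q$ with $Q \times [0,1]^{d-3}$, we have the same hypothesis in $\bbR^{d}$. Adding multiples of $1_{Q}$ to both sides and using transitivity, we get $m1_{Q} \preceq n1_{Q}$ for all $m \in \omega$. Since dilations normalize the group of motions, this holds for every dilate of $Q$ as well.

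Let $X$ and $Y$ be bounded sets with nonempty interior. Let $Q'$ be a dilate of $Q$ so small that $Y$ contains $n$ disjoint translates of $Q'$, and let $m$ be such that $X$ is covered by $m$ translates of $Q'$. Then $1_{X} \preceq m1_{Q'} \preceq n1_{Q'} \preceq 1_{Y}$, so $X$ is equidecomposable with a subset of $Y$. The same holds with $X$ and $Y$ exchanged. The Schr\"oder--Bernstein construction, which uses no choice, now shows that $X$ and $Y$ are equidecomposable.
\end{proof}

In particular, $\BT$ is equivalent to the duplication of the unit ball in $\bbR^{3}$. If $S$ is a finite subset of a group acting on some space, and $f = \langle f_{s} : s \in S \rangle$ is a family of real-valued functions on that space, we put
\[ \partial f = \sum_{s \in S} (f_{s} - sf_{s}). \]
One can think of $f_{s}(x)$ as an amount sent from $x$ to $sx$, so that $\partial f(x)$ is the net amount leaving $x$. Bounded flows of positive divergence are a familiar witness to nonamenability \cite{BW}, and flows were used to build equidecompositions in \cite{MU}.

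\begin{lemma}[$\ZF$]\label{flow}
Suppose that $S$ is a finite set of motions of $\bbR^{3}$, and that $f_{s} \colon \bbR^{3} \to \bbR$ $(s \in S)$ are bounded functions with $\partial f \geq 1$ everywhere. Then $\BT$ holds.
\end{lemma}

\begin{proof}
Adding constants, we may assume that $0 \leq f_{s} \leq K$ for all $s$. Fix $c \geq 1$ with $|s(0)| \leq c$ for all $s \in S$, so that $|s^{-1}x|$ and $|x|$ always differ by at most $c$. Let $N$ be such that $B_{3}$ is covered by $N$ translates of $B_{1}$, and fix $R \geq c$ with $cK|S|/R \leq 1/(2N)$. Let $\chi(x) = \max(0, \min(1, 2 - |x|/R))$. For $s \in S$, both $\chi$ and $s\chi$ vanish outside $B_{3R}$, and $|\chi - s\chi| \leq c/R$. Therefore
\[ \partial(\chi f) = \chi \cdot \partial f + \sum_{s \in S} (\chi - s\chi) \cdot sf_{s} \geq 1_{B_{R}} - \frac{1}{2N} 1_{B_{3R}}. \]
Let $M = 2N(|S|+1)$, let $u_{s}$ be the pile $\lfloor M \chi f_{s} \rfloor$, and let $w = \sum_{s} u_{s}$. Rounding costs at most $|S|$ at each point of $B_{3R}$ and nothing elsewhere, so
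\[ M1_{B_{R}} + \sum_{s \in S} su_{s} \leq (2|S|+1) 1_{B_{3R}} + w. \]
Since $w \preceq \sum_{s} su_{s}$ and $N(2|S|+1) \leq M - 1$, we get
\[ M1_{B_{R}} + w \preceq (M-1)1_{B_{R}} + w. \]
By cutting $w$ into finitely many parts and translating them, we find a pile $w'$ supported in $B_{R}$ with $w \preceq w' \preceq w$. The last display then holds with $w'$ in place of $w$. Fix $k \in \omega$ with $w' \leq k1_{B_{R}}$, and add $k1_{B_{R}} - w'$ to both sides. The result is the hypothesis of Lemma \ref{scale}, with $n = M + k - 1$.
\end{proof}

We will obtain such a flow from a rule which looks at the position of a point relative to a selector. Let $A = \bbZ[1/5]^{3}$, regarded as a group of translations of $\bbR^{3}$, and let $\Lambda$ be the group generated by the rotations
\[ a = \begin{pmatrix} 3/5 & -4/5 & 0 \\ 4/5 & 3/5 & 0 \\ 0 & 0 & 1 \end{pmatrix}, \qquad b = \begin{pmatrix} 1 & 0 & 0 \\ 0 & 3/5 & -4/5 \\ 0 & 4/5 & 3/5 \end{pmatrix}. \]
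Then $\Gamma = A \rtimes \Lambda$ is a countable group of motions. Let $\Omega$ be the set of nonempty $y \subseteq \Gamma$ which have at most one element in each coset of $A$, with the topology inherited from $2^{\Gamma}$. Note that $\Omega \cup \{\emptyset\}$ is compact. The group $\Gamma$ acts on $\Omega$ by homeomorphisms, via $g \cdot y = yg^{-1}$.

The proof of the next lemma is the standard argument for relative property (T), by way of invariant measures on a projective space (see \cite{BHV}). Its use for groups of Euclidean motions goes back to Margulis \cite{Margulis}. Norms of measures are total variation norms.

\begin{lemma}[$\ZFC$]\label{kazhdan}
There exist a finite $S \subseteq \Gamma$ and an $\epsilon > 0$ such that $\sum_{s \in S} \|s\mu - \mu\| \geq \epsilon$ for every Borel probability measure $\mu$ on $\Omega$.
\end{lemma}

\begin{proof}
If not, there are probability measures $\mu_{n}$ ($n \in \omega$) with $\|g\mu_{n} - \mu_{n}\| \to 0$ for each $g \in \Gamma$. Let $\nu$ be a convex combination, with positive coefficients, of all the measures $g\mu_{n}$. Then $\nu$ is quasi-invariant, and $\pi(g)\xi = (d(g\nu)/d\nu)^{1/2} \cdot g\xi$ defines a unitary representation of $\Gamma$ on $L^{2}(\Omega, \nu)$. The unit vectors $\xi_{n} = (d\mu_{n}/d\nu)^{1/2}$ satisfy
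\[ \|\pi(g)\xi_{n} - \xi_{n}\|^{2} \leq \|g\mu_{n} - \mu_{n}\| \to 0 \qquad (g \in \Gamma). \]
Enumerate $\Lambda$ as $\langle \lambda_{j} : j \in \omega \rangle$. Let $D$ be the set of $y \in \Omega$ such that $\lambda_{j} \in y$ for the least $j$ with $y \cap \lambda_{j}A \neq \emptyset$. The sets $t \cdot D$ ($t \in A$) form a Borel partition of $\Omega$. Hence the restriction of $\pi$ to $A$ is a multiple of the regular representation, and its projection-valued measure $E$ on the dual group $\hat{A}$ vanishes on Haar null sets.

Define probability measures on $\hat{A}$ by $\sigma_{n}(X) = \langle E(X)\xi_{n}, \xi_{n} \rangle$. They have the following properties.
\begin{enumerate}
\item Each $\sigma_{n}$ vanishes on Haar null sets.
\item The $\sigma_{n}$-measure of each neighborhood of the identity tends to $1$. This is because the Fourier coefficients $\langle \pi(t)\xi_{n}, \xi_{n} \rangle$ tend to $1$.
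\item For $\lambda \in \Lambda$, acting on $\hat{A}$ by the dual action, $\|\lambda\sigma_{n} - \sigma_{n}\| \to 0$. This is because $\pi(\lambda)E(X)\pi(\lambda)^{-1} = E(\lambda X)$.
\end{enumerate}
Let $\bbQ_{5}$ be the field of $5$-adic numbers, and write $\{z\}_{5}$ for the $5$-adic fractional part of $z$. Let $q$ send $(v,w) \in \bbR^{3} \times \bbQ_{5}^{3}$ to the character $t \mapsto \exp(2\pi i (v \cdot t - \{w \cdot t\}_{5}))$. This identifies $\hat{A}$ with the quotient of $\bbR^{3} \times \bbQ_{5}^{3}$ by the diagonal copy of $A$, which is discrete. Since the matrices in $\Lambda$ are orthogonal, $\lambda q(v,w) = q(\lambda v, \lambda w)$.

Fix an open neighborhood $O$ of $0$ on which $q$ is injective. Define a Borel map $\theta$ from $\hat{A}$ to the projective plane over $\bbQ_{5}$ by letting $\theta(q(v,w))$ be the line through $w$ when $(v,w) \in O$ and $w \neq 0$, and letting $\theta$ be constant elsewhere. Then $\theta$ commutes with $a$ and $b$ at Haar almost every point of $q[O \cap a^{-1}O \cap b^{-1}O]$. The projective plane is compact, so the measures $\theta_{*}\sigma_{n}$ have a weak limit point $\tau$, which is a probability measure. By (1), (2) and (3), $\tau$ is invariant under $a$ and $b$.

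Let $\iota \in \bbQ_{5}$ be a square root of $-1$. The numbers $3 + 4\iota$ and $3 - 4\iota$ have sum $6$ and product $25$, so one of them is a unit and the other has valuation $2$. The eigenvalues $1$ and $(3 \pm 4\iota)/5$ of $a$ thus have three distinct absolute values. It follows that every point of the projective plane converges to an eigenline under iteration of $a$. By Poincar\'e recurrence, $\tau$ concentrates on the eigenlines of $a$, which are $[0:0:1]$ and $[1:\pm\iota:0]$. For the same reason it concentrates on those of $b$, which are $[1:0:0]$ and $[0:1:\pm\iota]$. These two sets are disjoint, giving a contradiction.
\end{proof}

\begin{lemma}[$\ZF$]\label{rule}
There exist a finite $S \subseteq \Gamma$ and bounded locally constant functions $\varphi_{s} \colon \Omega \to \bbZ$ $(s \in S)$ such that $\partial\varphi \geq 1$ everywhere on $\Omega$.
\end{lemma}

\begin{proof}
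A finite family of locally constant integer-valued functions is coded by a real which lists basic open sets covering $\Omega$, along with the values taken on each. The assertion that a real codes a family as in the lemma is $\Pi^{1}_{1}$. By Mostowski absoluteness it is enough to find such a real in $L$, so we may assume $\AC$.

Let $S$ and $\epsilon$ be given by Lemma \ref{kazhdan}, and let $K = 2/\epsilon$. Call $\langle \psi_{s} : s \in S \rangle$ \emph{admissible} if each $\psi_{s}$ is a locally constant function from $\Omega$ to $[-K,K]$. We claim that for each nonempty compact $C \subseteq \Omega$ there is an admissible $\psi$ with $\partial\psi > 1$ on $C$.

Suppose otherwise. In the space of continuous functions on $C$, the restrictions of the functions $\partial\psi$ form a convex set disjoint from the open convex set of functions which are everywhere greater than $1$. By the Hahn--Banach theorem these sets are separated by a nonzero functional. The functional is bounded below on the second set, so it is positive. Normalizing, we get a probability measure $\mu$ on $C$ with $\int \partial\psi \, d\mu \leq 1$ for all admissible $\psi$. However,
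\[ \int \partial\psi \, d\mu = \sum_{s \in S} \int \psi_{s} \, d(\mu - s^{-1}\mu). \]
As $\Omega$ is a zero-dimensional Polish space, the supremum of the right side over all admissible $\psi$ is $K\sum_{s} \|s\mu - \mu\| \geq 2$. This proves the claim.

The bound $K$ does not depend on $C$, and this allows us to patch the solutions together. Write $\Gamma$ as an increasing union of nonempty finite sets $F_{j}$ such that $F_{j}s \cup F_{j}s^{-1} \subseteq F_{j+1}$ for all $s \in S$. For $y \in \Omega$, let $\rho(y)$ be the least $j$ such that $y$ meets $F_{j}$. Then $\rho$ is locally constant, each set $\{y : \rho(y) \leq j\}$ is compact, and $|\rho - s\rho| \leq 1$ for $s \in S$. Fix an integer $R \geq 4K|S|$, and for $k \in \omega$ let
\[ \chi_{k} = \max(0, 1 - |\rho/R - k|). \]
Then $\sum_{k} \chi_{k} = 1$, and $\sum_{k} |\chi_{k} - s\chi_{k}| \leq 2/R$ for each $s \in S$. By the claim there are admissible families $\psi^{k}$ with $\partial\psi^{k} > 1$ on $\{y : \rho(y) \leq (k+1)R\}$, a set containing the support of $\chi_{k}$. The family $\psi_{s} = \sum_{k} \chi_{k}\psi^{k}_{s}$ is admissible, and
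\[ \partial\psi = \sum_{k} \chi_{k} \cdot \partial\psi^{k} + \sum_{s \in S}\sum_{k} (\chi_{k} - s\chi_{k}) \cdot s\psi^{k}_{s} \geq 1 - \frac{2K|S|}{R} \geq \frac{1}{2}. \]
The functions $\varphi_{s} = \lfloor 2(|S|+1)\psi_{s} \rfloor$ are then as required.
\end{proof}

Our main theorem follows from Lemmas \ref{flow} and \ref{rule}.

\begin{theorem}[$\ZF$]\label{vitali}
If there is a selector for $\bbR/\bbQ$, then $\BT$ holds.
\end{theorem}

\begin{proof}
Let $X_{0}$ be a selector for $\bbR/\bbQ$, and let $C$ be a set of representatives for the cosets of $A$ in the countable group $\bbQ^{3}$. Then $X = X_{0}^{3} + C$ has exactly one point in each coset of $A$ in $\bbR^{3}$. For $x \in \bbR^{3}$ let
\[ y(x) = \{ g \in \Gamma : gx \in X \}. \]
This set contains a translation, so it is nonempty. If $t \in A$ and both $g$ and $tg$ are in $y(x)$, then $gx$ and $gx + t$ are in $X$, so $t = 0$. Thus $y(x) \in \Omega$. Furthermore, $y(gx) = y(x)g^{-1} = g \cdot y(x)$ for all $g \in \Gamma$.

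Let $S$ and $\varphi$ be as in Lemma \ref{rule}, and put $f_{s}(x) = \varphi_{s}(y(x))$. These functions are bounded, and $\partial f(x) = \partial\varphi(y(x)) \geq 1$ for every $x$. Lemma \ref{flow} gives $\BT$.
\end{proof}

\begin{corollary}[$\ZF$]\label{hom}
The existence of any one of the following implies $\BT$:
\begin{itemize}
\item a discontinuous homomorphism between the additive groups of two separable Banach spaces;
\item a discontinuous automorphism of the complex field;
\item a Hamel basis for $\bbR$ over $\bbQ$.
\end{itemize}
\end{corollary}

\begin{proof}
The first gives a selector for $\bbR/\bbQ$, by the theorem of \cite{LZ} quoted above. The second is an instance of the first, and so is any coordinate function of a Hamel basis.
\end{proof}

We turn now to ultrafilters. Here the idea is that, along an ultrafilter, a cube is a pointwise limit of Borel sets of small measure. To use this we need to compress all small Borel sets with one fixed finite set of motions. The tool is the spectral gap theorem of Drinfeld \cite{Drinfeld} (see also \cite{LPS}): there is a finite symmetric set of rotations whose averaging operator has norm less than $1$ on the functions of mean zero in $L^{2}(S^{2})$. Grabowski, M\'ath\'e and Pikhurko \cite{GMP} used this theorem, and a passage from spheres to solid sets, to construct equidecompositions which are Borel off a null set. The next lemma has no exceptional set. In this respect it is close to Slutsky's recent solution of the Borel Ruziewicz problem \cite{Slutsky}, and we claim no novelty for what it says about finitely additive Borel measures. The closure operation in its proof was suggested by on-line matching in expander graphs \cite{FFP}.

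From here on, $Q$ is the open cube $(2,3) \times (0,1)^{2}$.

\begin{lemma}[$\ZFC$]\label{small}
There exist $\delta > 0$, $n \in \omega$ and a finite set $F$ of motions such that for each Borel $X \subseteq Q$ of Lebesgue measure less than $\delta$ there are Borel piles $u_{g}$ $(g \in F)$ with
\begin{equation}\label{eq}
\sum_{g \in F} u_{g} = (n+1)1_{X} \quad\text{and}\quad \sum_{g \in F} gu_{g} \leq n1_{Q}.\tag{$*$}
\end{equation}
\end{lemma}

\begin{proof}
Let $m$ denote normalized surface measure on any sphere. Taking a power of Drinfeld's operator, we get a list $s_{1}, \ldots, s_{3\ell}$ of rotations, closed under inverses with multiplicity, whose averaging operator $T$ has norm at most $1/18$ on functions of mean zero. Let $S$ be the set of rotations in the list. For $Z \subseteq \bbR^{3} \setminus \{0\}$ let
\[ \Phi(Z) = \{ x : s_{i}x \in Z \text{ for more than } \ell/2 \text{ values of } i \}. \]
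The operation $\Phi$ is monotone, commutes with increasing unions, preserves Borel sets, and acts separately on each sphere centered at $0$. Let $\cl(Z)$ be the union of the increasing sequence given by $Z^{0} = Z$ and $Z^{j+1} = Z \cup \Phi(Z^{j})$. Then $\Phi(\cl(Z)) \subseteq \cl(Z)$.

Work first inside one sphere centered at $0$. If $Z$ is Borel and $m(Z) \leq 1/12$, then $T1_{Z} - m(Z) > 1/12$ on $\Phi(Z)$. By Chebyshev's inequality,
\[ m(\Phi(Z)) \leq (12/18)^{2} m(Z) \leq m(Z)/2. \]
By induction, $m(\cl(Z)) \leq 2m(Z)$ whenever $m(Z) < 1/24$. Next we show that if $C$ is compact and $m(C) < 1/24$, then $\Phi^{k}(\cl(C))$ is empty for some $k$. Write $N_{\epsilon}(Z)$ for the $\epsilon$-neighborhood of $Z$ in the sphere, and fix $\epsilon > 0$ with $m(N_{\epsilon}(C)) < 1/24$. As the $s_{i}$ are isometries, $N_{\epsilon}(\Phi(Z)) \subseteq \Phi(N_{\epsilon}(Z))$ for all $Z$. Hence
\[ N_{\epsilon}(\Phi^{k}(\cl(C))) \subseteq \Phi^{k}(\cl(N_{\epsilon}(C))). \]
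The right side has measure at most $2^{-k}$. For large $k$ this is less than the measure of a cap of radius $\epsilon$, and then $\Phi^{k}(\cl(C)) = \emptyset$.

Now suppose that $Y \subseteq \bbR^{3} \setminus \{0\}$ is bounded and $\sigma$-compact, and meets each sphere centered at $0$ in a set of measure less than $1/24$. We claim that $2\ell 1_{Y} \preceq \ell 1_{SY}$, using Borel piles and motions from $S$. Write $Y$ as an increasing union of compact sets $C_{j}$. Let $Z_{j} = \cl(C_{j})$, $Z_{-1} = \emptyset$ and $Z = \bigcup_{j} Z_{j}$. For $x \in Z$, let $j(x)$ be the least $j$ with $x \in Z_{j}$. The sets $\Phi^{k}(Z_{j(x)})$ decrease with $k$, and by the previous paragraph there is a largest $k = k(x)$ for which $x \in \Phi^{k}(Z_{j(x)})$. Define a total preorder $\sqsubseteq$ on $\bbR^{3} \setminus \{0\}$ by comparing the pairs $(j(x), -k(x))$ lexicographically, and putting the points outside $Z$ last.

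For each $x$, there are at most $\ell$ values of $i$ such that $s_{i}x \in Z$ and $s_{i}x \sqsubseteq x$. If $x \notin Z$, this holds because $\Phi(Z) \subseteq Z$. If $x \in Z$, with $j = j(x)$ and $k = k(x)$, then each such $s_{i}x$ lies in $Z_{j-1}$ or in $\Phi^{k}(Z_{j})$, while $x$ belongs neither to $\Phi(Z_{j-1})$ nor to $\Phi^{k+1}(Z_{j})$.

So for each $x \in Y$ there are at least $2\ell$ indices $i$ with $s_{i}x \not\sqsubseteq x$. Send one unit from $x$ to $s_{i}x$ for the first $2\ell$ of these. If a point $z$ receives a unit through the index $i$, then $s_{i}^{-1}z \in Z$ and $s_{i}^{-1}z \sqsubseteq z$. As the list is closed under inverses, $z$ receives at most $\ell$ units. This proves the claim.

Let $c$ be such that $B_{4}$ is covered by $c$ translates of $Q$. Let $n = 2\ell c$, fix $t$ with $2^{t}\ell > n$, and let $\eta = (3\ell)^{-t}/24$. Suppose that $Y \subseteq Q$ is $\sigma$-compact and meets each sphere centered at $0$ in a set of measure less than $\eta$. Then the claim applies to each of $Y, SY, \ldots, S^{t-1}Y$. Since $Q \subseteq B_{4}$,
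\[ (n+1)1_{Y} \leq 2^{t}\ell 1_{Y} \preceq \ell 1_{S^{t}Y} \leq \ell 1_{B_{4}} \preceq \ell c 1_{Q}. \]
The piles used here are Borel, and the motions come from a finite set which does not depend on $Y$. The same holds with the center $0$ replaced by $o = (1,0,0)$.

Let $\delta = \eta^{2}/4$. By outer regularity it suffices to treat an open $X \subseteq Q$ of measure less than $\delta$, and it suffices to split $X$ into two sets $Y$ and $Y'$ as above, one for each center. Let $J \subseteq [1,4]$ be the set of $r$ such that $X$ meets the sphere of radius $r$ about $0$ in a set of measure greater than $\eta/2$. By Fatou's lemma $J$ is open, and integration in polar coordinates shows that its length is at most $\delta/\eta$. The sets $Y = \{x \in X : |x| \notin J\}$ and $Y' = X \setminus Y$ are $\sigma$-compact, and $Y$ is as required for the center $0$. A sphere about $o$ which meets $Q$ has radius $r \geq 1$. On such a sphere $|x|^{2}$ is uniformly distributed over an interval of length $4r$, since $|o + rv|^{2} = 1 + r^{2} + 2rv_{1}$ for unit vectors $v$. The squares of the elements of $J$ form a set of length at most $8\delta/\eta$. So $Y'$ meets the sphere in a set of measure at most $2\delta/\eta < \eta$.
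\end{proof}

The next two theorems both come from applying Lemma \ref{small} inside an inner model of $\ZFC$. Given Borel codes for $X$ and the piles $u_{g}$, statement \eqref{eq} is $\Pi^{1}_{1}$, so it remains true when the codes are interpreted in the full universe.

\begin{theorem}[$\ZF$]\label{ultra}
If there is a nonprincipal ultrafilter on $\omega$, then $\BT$ holds.
\end{theorem}

\begin{proof}
Let $U$ be such an ultrafilter. Let $\delta$, $n$ and $F$ be given by Lemma \ref{small} in $L$, and fix an integer $k > \max(1, 1/\delta)$. For $x \in Q$, let $d_{i}(x) = \lfloor k^{i+1}x_{1} \rfloor \bmod k$. For $i < j$ in $\omega$, the set
\[ X_{ij} = \{ x \in Q : d_{i}(x) = d_{j}(x) \} \]
has measure $1/k$. Working in $L$, choose for all $i < j$ codes for Borel piles $u^{ij}_{g}$ satisfying \eqref{eq} for $X_{ij}$. These piles take values in $\{0, \ldots, n+1\}$, so we may define
\[ u_{g}(x) = \lim_{i \to U} \lim_{j \to U} u^{ij}_{g}(x). \]
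For each $x \in Q$, the function $i \mapsto d_{i}(x)$ is constant on a set in $U$. The corresponding iterated limit of the functions $1_{X_{ij}}$ is therefore $1_{Q}$. Limits along $U$ preserve finite sums and inequalities, so $\sum_{g} u_{g} = (n+1)1_{Q}$ and $\sum_{g} gu_{g} \leq n1_{Q}$. Lemma \ref{scale} gives $\BT$.
\end{proof}

\begin{theorem}[$\ZF$]\label{random}
Suppose that $M$ is an inner model of $\ZFC$ and that no real is random over $M$. Then $\BT$ holds.
\end{theorem}

\begin{proof}
Let $n$ and $F$ be given by Lemma \ref{small} in $M$, and let $\Delta$ be the countable group generated by $F$. In $M$, form a wellordered list of codes for all the $\Delta$-invariant null Borel sets $N_{\alpha} \subseteq \bbR^{3}$, along with codes for piles $u^{\alpha}_{g}$ satisfying \eqref{eq} for $N_{\alpha} \cap Q$. By hypothesis each $x \in \bbR^{3}$ lies in a null Borel set coded in $M$, and thus in some $N_{\alpha}$. Let $\alpha(x)$ be the least such $\alpha$, and put $u_{g}(x) = u^{\alpha(x)}_{g}(x)$. Then $\sum_{g} u_{g} = (n+1)1_{Q}$. Since $\alpha(g^{-1}x) = \alpha(x)$ for all $g \in F$, we also have $\sum_{g} gu_{g} \leq n1_{Q}$. Again Lemma \ref{scale} gives $\BT$.
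\end{proof}

It follows that $\BT$ does not imply the existence of any of the objects considered so far, even in the presence of Dependent Choice ($\DC$), as each of them yields a set without the Baire property.

\begin{corollary}\label{baire}
If $\ZF$ is consistent, then so is $\ZF + \DC$ together with the following statements:
\begin{itemize}
\item every set of reals has the Baire property (so that every homomorphism between Polish groups is continuous);
\item $\BT$ holds.
\end{itemize}
\end{corollary}

\begin{proof}
Carry out the construction of \cite[Section 7]{Shelah} over $L$. It produces a generic extension with an inner model of $\ZF + \DC$ in which all sets of reals have the Baire property. The forcing is c.c.c.\ and is the union of an $\omega_{1}$-chain of complete subforcings which are \emph{sweet}, so each real is added by a sweet forcing. By definition, a sweet forcing has a dense subset of the form $\bigcup_{m \in \omega} P_{m}$ with each $P_{m}$ directed.

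It is well known that such a forcing adds no random reals. Indeed, let $\dot{r}$ be a name for an element of $2^{\omega}$. The finite binary strings which no member of $P_{m}$ excludes as an initial segment of $\dot{r}$ form an infinite tree. Let $r_{m}$ be a branch of this tree. By density, $\dot{r}$ is forced into the null set $\bigcap_{k}\bigcup_{m} [r_{m} {\restriction} (m+k)]$. Thus Theorem \ref{random} applies in Shelah's model, with $M = L$.
\end{proof}

Our last result marks the limits of these implications. A selector for $\bbR/\bbQ$ gives an injection of $\bbR/\bbQ$ into $\bbR$. A nonprincipal ultrafilter gives a nonzero group homomorphism from $\cP(\omega)/\Fin$, under symmetric difference, to $\bbZ/2\bbZ$. These weaker objects do not suffice for $\BT$, and the line cannot be replaced with the circle $\bbT = \bbR/\bbZ$ in Corollary \ref{hom}. In view of Theorem \ref{vitali}, this strengthens the result of Larson and Zapletal, stated in \cite{LZ}, that a discontinuous endomorphism of $\bbT$ does not give a Vitali set. The first claim in the proof is an instance of their method of balanced forcing \cite{GST}. What we add is that a balanced condition can be chosen at random according to a canonical law.

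\begin{theorem}\label{sharp}
If $\ZFC$ with a strongly inaccessible cardinal is consistent, then so is $\ZF + \DC$ together with the following statements:
\begin{itemize}
\item there is an injection from $\bbR/\bbQ$ into $\bbR$;
\item there is a nonzero group homomorphism from $\cP(\omega)/\Fin$ to $\bbZ/2\bbZ$;
\item there is a discontinuous homomorphism from $\bbT$ to itself;
\item $\BT$ fails.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\kappa$ be strongly inaccessible, let $V[G]$ be an extension by the Levy collapse $\mathrm{Coll}(\omega, {<}\kappa)$, and let $W$ be the model $L(\bbR)$ of $V[G]$. An \emph{intermediate model} is a submodel of $V[G]$ which is a generic extension of $V$ by a forcing of size less than $\kappa$. We use the following facts from \cite{Solovay}. The model $W$ satisfies $\DC$, and each real lies in an intermediate model. If $N$ is intermediate, then its sets of rank less than $\kappa$ are countable in $W$, and $V[G]$ is a Levy collapse extension of $N$. By homogeneity, the truth in $W$ of a statement about such sets and ordinals is expressible in $N$, by a formula which does not depend on $N$.

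Let $K$ be the group $\bbT \times \cP(\omega)$. In $W$, let $P$ be the set of triples $p = (h_{p}, f_{p}, c_{p})$, where $h_{p}$ is a homomorphism from a countable subgroup of $K$ to $\bbT$, $c_{p}$ is a countable set of reals, and $f_{p}$ is a partial injection from $\bbR/\bbQ$ to $c_{p}$. Put $q \leq p$ if each coordinate of $q$ contains the corresponding coordinate of $p$, and $f_{q} \setminus f_{p}$ takes no values in $c_{p}$. This order is $\sigma$-closed, so it adds no reals and preserves $\DC$. Since $\bbT$ is divisible, it adds a homomorphism $h \colon K \to \bbT$ defined everywhere, along with an injection of $\bbR/\bbQ$ into $\bbR$. Force below a condition which makes $h$ vanish on $(\bbQ/\bbZ) \times \Fin$, but not at $(\sqrt{2}, \emptyset)$ or at $(0, \omega)$. The restrictions of $h$ to the two factors then witness the second and third statements.

A \emph{total triple} of a model $N$ is a triple $(h, f, \bbR \cap N) \in N$, where $h$ is a homomorphism from $K \cap N$ to $\bbT$, and $f$ is an injection from $(\bbR/\bbQ) \cap N$ to $\bbR$. If $N$ is intermediate, such a triple is a condition in $P$.

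\smallskip
\emph{Claim 1. A total triple $q$ of an intermediate model $N$ decides each statement of the forcing language of $P$ whose names are definable in $W$ from ordinals and reals of $N$.}

Suppose that $q$ has extensions deciding such a statement in opposite ways. Each lies in a generic extension of $N$ by a forcing of size less than $\kappa$. For each, some condition of that forcing forces that the object named is an extension of $q$ which decides the statement in that way in $W$. Taking mutually generic filters $H_{0}, H_{1} \in V[G]$ through these conditions, we get incompatible $q_{0}, q_{1} \leq q$ with $q_{i} \in N[H_{i}]$. The reals common to $N[H_{0}]$ and $N[H_{1}]$ are those of $N$. So the domains of $h_{q_{0}}$ and $h_{q_{1}}$ intersect in $K \cap N$, and these maps have a common extension to the sum of their domains. Likewise the domains of $f_{q_{0}}$ and $f_{q_{1}}$ intersect in the domain of $f_{q}$. The values of $f_{q_{i}} \setminus f_{q}$ lie in $N[H_{i}] \setminus N$, so they avoid $c_{q_{1-i}}$. Hence $q_{0}$ and $q_{1}$ are compatible, a contradiction.

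\smallskip
\emph{Claim 2. In $\ZFC$ one can define, from a condition $p$ alone, a probability measure algebra $(\bbB, \mu)$ and a $\bbB$-name $\dot{q}$ for a total triple of the extension, with $\dot{q} \leq p$.}

We define an iteration of length $\omega_{1}$, starting from $h_{p}$ and $f_{p}$. Suppose that we have reached a model containing partial maps $h$ and $f$. The homomorphisms from the group $K$ of this model to $\bbT$ which extend $h$ form a nonempty coset of a closed subgroup of $\bbT^{K}$. This coset carries a unique Haar probability measure. Take its product with $[0,1]^{I}$, where $I$ is the set of cosets of $\bbQ$ outside the domain of $f$, and force with the measure algebra of the product. The coordinate functions name extensions of $h$ and $f$ to all the arguments in the present model. The new values of $f$ are distinct and lie outside this model, so $f$ remains injective and its new values avoid $c_{p}$.

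A two-step iteration of probability algebras is a probability algebra, whose measure is obtained by integrating the name for the second measure. At limit stages take the metric completion of the union of the earlier algebras, and the unions of the earlier maps. At stage $\omega_{1}$ the union is already complete, and each real of the extension appears at a countable stage, so the final maps are total. No arbitrary choices were made, and this proves the claim. In an intermediate model, $\bbB$ has size less than $\kappa$.

\smallskip
Suppose now that some $p \in P$ forces that $\dot{X}_{1}, \ldots, \dot{X}_{k}$ partition $B_{2}$ and that $g_{1}\dot{X}_{1}, \ldots, g_{k}\dot{X}_{k}$ partition $B_{1}$, where the $g_{i}$ are motions. The names are definable in $W$ from ordinals and a real $z$. Fix an intermediate model $N$ containing $z$, the $g_{i}$ and a real coding $p$.

Let $N' \supseteq N$ be intermediate, and form $(\bbB, \mu)$ and $\dot{q}$ in $N'$. For $x \in \bbR^{3} \cap N'$, let $t_{i}^{N'}(x)$ be the $\mu$-measure of the Boolean value of the statement ``in $W$, $\dot{q}$ forces $x \in \dot{X}_{i}$''. Every nonzero element of $\bbB$ belongs to an $N'$-generic filter in $V[G]$, and Claim 1 applies to the resulting total triple. It follows that
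\[ \sum_{i} t_{i}^{N'}(x) = 1_{B_{2}}(x) \quad\text{and}\quad \sum_{i} t_{i}^{N'}(g_{i}^{-1}x) = 1_{B_{1}}(x). \]
In $V[G]$, almost every $x \in \bbR^{3}$ is random over $N$. For such $x$ let $t_{i}(x) = t_{i}^{N[x]}(x)$. This number is defined in $N[x]$ by a fixed formula from $x$ and parameters in $N$, so $t_{i}$ is Lebesgue measurable, by Solovay's argument. The point $g_{i}^{-1}x$ is also random over $N$, and $N[g_{i}^{-1}x] = N[x]$. Hence $\sum_{i} t_{i} = 1_{B_{2}}$ and $\sum_{i} g_{i}t_{i} = 1_{B_{1}}$ almost everywhere. Integrating, we find that $B_{1}$ and $B_{2}$ have the same volume. This contradiction shows that $P$ forces the failure of $\BT$.
\end{proof}

Several questions remain. The first two are meant over $\ZF + \DC$.
\begin{enumerate}
\item Does a Vitali set give a paradoxical decomposition of the sphere $S^{2}$ by rotations? The proof of Theorem \ref{vitali} makes essential use of translations.
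\item Does $\BT$ follow from the existence of a finitely additive probability measure on $\cP(\omega)$ which vanishes on finite sets? This would be a common strengthening of Theorem \ref{ultra} and Pawlikowski's theorem.
\item Is the inaccessible cardinal needed for Theorem \ref{sharp}?
\end{enumerate}

\end{document}
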